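\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\loc}{_\mathrm{loc}}
\newcommand{\Oh}{\mathcal{O}}
\renewcommand{\phi}{\varphi}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}

\title{Inverse problems for wave equations on Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{wave equation, globally hyperbolic manifold, Lorentzian Calder\'on problem, Cauchy evolution, Carleman estimate}
\subjclass[2020]{35R30, 35L05, 58J45}

\begin{document}

\begin{abstract}
We recover wave operators with smooth time-dependent coefficients, including the Lorentzian metric, from their solutions.
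The causal propagator on the outer side of a strictly null-convex timelike hypersurface determines the operator across the hypersurface, up to the natural gauge.
This gives uniqueness in the Lorentzian Calder\'on problem wherever one of the two spacetimes is swept out by such hypersurfaces.

We also show that the Cauchy evolution determines every compactly supported perturbation of a wave operator on a globally hyperbolic manifold with noncompact Cauchy hypersurfaces.
Here neither convexity nor smallness is assumed.
\end{abstract}

\maketitle

\section*{Introduction}

On a globally hyperbolic manifold, a wave operator determines the propagation of waves.
B\"ar and Tagne Wafo \cite{BTW15} established this for finite energy data on spacelike and on characteristic hypersurfaces.
We study the converse question: do the waves, observed in part of the spacetime, determine the operator elsewhere?
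The unknowns are the metric, a connection and a potential, all of which may depend on time in an arbitrary smooth way.

Two kinds of observation will be considered.
In the \emph{Lorentzian Calder\'on problem} waves are sent and received outside a timelike cylinder, or on its boundary.
In the \emph{inverse Cauchy problem} one knows the map from Cauchy data at an early time to Cauchy data at a late time.
This is the scattering operator, which appears in quantum field theory as the relative Cauchy evolution \cite{BFV03}.

For time-independent coefficients the first problem is solved by the boundary control method of Belishev and Kurylev \cite{BK92} together with Tataru's unique continuation theorem \cite{Ta95}.
Eskin \cite{Es17} treated coefficients which are analytic in time.
The unique continuation behind these results fails for smooth coefficients \cite{AB95}.
In the smooth case, time-dependent potentials can be recovered on Minkowski space \cite{St89}.
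Alexakis, Feizmohammadi and Oksanen recovered them when the metric is \emph{known} and satisfies a curvature bound \cite{AFO22} or is close to the Minkowski metric \cite{AFO25}.
For an unknown metric, boundary measurements give the boundary jets and the null lens relation \cite{SY18}.
Oksanen, Rakesh and Salo \cite{ORS24} showed that they distinguish the Minkowski metric from its compactly supported globally hyperbolic perturbations.
General time-dependent geometries have been reconstructed for nonlinear equations \cite{KLU18}, by means of wave interactions which do not occur for linear ones.

We show that the causal propagator determines a wave operator across every strictly null-convex timelike hypersurface (Theorem~\ref{thm:local}).
Hence it determines the operator in any region swept out by such hypersurfaces (Theorem~\ref{thm:global}).
For formally selfadjoint operators so does the Dirichlet-to-Neumann map (Corollary~\ref{cor:DN}).
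The convexity assumption is a Lorentzian version of the foliation condition of Stefanov, Uhlmann and Vasy \cite{SUV21}.
It is conformally invariant and $C^1$-open on compact sets, and it is imposed on only one of the two metrics.
For instance, every metric which is uniformly $C^1$-close to the Minkowski metric on an infinite cylinder is determined by its Dirichlet-to-Neumann map (Corollary~\ref{cor:cylinder}).

For the inverse Cauchy problem convexity is not needed.
If two wave operators agree outside a compact set and have the same Cauchy evolution, then they are equivalent, provided the Cauchy hypersurfaces are noncompact (Theorem~\ref{thm:Cauchy}).
Conjugate points and trapped light rays are allowed.
An example shows that noncompactness cannot be dropped.
We do not settle the Calder\'on problem for noncompact unknown regions without convexity.

The proofs use smooth solutions which remain solutions when they are cut off along a lightlike hypersurface.
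Their Goursat data then obey a transport equation which involves the unknown coefficients.
The main observation is that this property can be transferred from one spacetime to the other by causality.
In the timelike case this is done by fitting together a retarded and an advanced wave with the same front.

Several ingredients come from earlier work.
Carleman estimates were introduced into coefficient problems by Bukhgeim and Klibanov \cite{BuK81}.
Rakesh and Salo \cite{RS20} combined them with traces on characteristic hypersurfaces and, for time-independent potentials, joined two waves along such a hypersurface.
Integration over the time delay of the front is due to Krishnan, Rakesh and Senapati \cite{KRS21}.
Solutions are used as coordinates in \cite{LLS20,ORS24}.

The first section collects facts on null geodesics, propagators and pseudoconvexity.
The second one proves the comparison theorem on which all results rest.
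The third and fourth sections treat the two inverse problems.
The waves with a sharp front are constructed in the appendix.

\section{Preliminaries}

A \emph{spacetime} is a connected, timeoriented, globally hyperbolic Lorentzian manifold of dimension $n+1\ge3$ and signature $(-+\cdots+)$.
All coefficients are smooth.
Vector bundles are real of rank $r$; complex bundles are regarded as real ones.
The Heaviside function is denoted by $H$.

\subsection{Null geodesics}
We refer to \cite[Ch.~3 and 9]{BEE96} for this subsection.
Every point has arbitrarily small causally convex neighborhoods which lie in a convex normal neighborhood.
A null geodesic segment in such a neighborhood will be called \emph{short}.
A causal curve which stays in a compact set has an endpoint.

A null geodesic segment is \emph{regular} if it is the only causal curve between its endpoints and these are not conjugate along it.
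Short segments are regular, and so are proper subsegments of achronal null segments.
Regularity is an open condition on null segments.

Let $\mu$ be a future-directed timelike curve defined near $0$.
Its \emph{retarded time} is
\[
\phi(x) := \sup\{s \mid x\in J^+(\mu(s))\}.
\]
Suppose that a regular future-directed segment runs from $\mu(0)$ to $x$.
By the limit curve theorem and the implicit function theorem, $\phi$ is smooth near $x$.
Its gradient is nonzero, null, and tangent to the segment.
Near $x$ we have $\{\phi\ge s\}=J^+(\mu(s))$ and $\{\phi>s\}=I^+(\mu(s))$.

\subsection{The causal propagator}
A \emph{wave operator} on a vector bundle $S\to M$ is a differential operator of the form $P=-g^{\mu\nu}\partial_\mu\partial_\nu+\text{lower order terms}$.
It has unique Green's operators $G^\pm$ with $\supp(G^\pm f)\subset J^\pm(\supp f)$.
The \emph{causal propagator} is $E:=G^+-G^-$.
We need the following standard facts about $E$ and its kernel $E(x,y)$, see \cite{BGP07,DH72}.
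\begin{enumerate}[(E1)]
\item
We have $PE=EP=0$.
The operator $E$ and its transpose map $H^k_c$ continuously to $H^k\loc$ for all $k$.
\item
The wave front sets of $E(x,\cdot)$ and of $E(\cdot,x)$ consist precisely of the nonzero covectors tangent to the null geodesics through $x$.
\item
Near a pair of distinct endpoints of a short null segment, $E(x,y)$ is a conormal distribution along $\{\sigma=0\}$ with invertible principal symbol.
Here $\sigma(x,y)$ is the signed squared geodesic distance.
\end{enumerate}

\begin{lem}\label{lem:jets}
Let $p\neq y$ be joined by a short null segment and let $V$ be a neighborhood of $y$.
Then every $1$-jet at $p$ is the jet of $Ef$ for some $f\in C^\infty_c(V;S)$.
\end{lem}

\begin{proof}
Suppose that the functional $u\mapsto \ell^\nu(\partial_\nu u(p))+\ell(u(p))$ annihilates all these sections.
Apply it to the first variable of $E$ and take the principal symbol.
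By (E3) we get $\ell^\nu\,\partial_{x^\nu}\sigma(p,y')=0$ for all $y'$ near $y$ on the light cone of $p$.
The covectors $d_x\sigma(p,y')$ fill an open subset of the null cone, so they span $T^*_pM$.
Hence $\ell^\nu=0$, and then $\ell=0$ by (E3) again.
\end{proof}

The next proof uses Low's observation \cite{Lo06} that light cannot refocus if the Cauchy hypersurfaces are noncompact.

\begin{lem}\label{lem:separate}
Let $M$ have noncompact Cauchy hypersurfaces and let $x,x'\in M$.
Suppose that there is a linear map $T:S_{x'}\to S_x$ with $(Ef)(x)=T((Ef)(x'))$ for all $f$ supported near $x$.
Then $x=x'$.
\end{lem}

\begin{proof}
By (E2), every null geodesic through $x$ passes through $x'$.
Suppose $x'\neq x$, say $x'\in J^+(x)$.
Beyond $x'$ all these geodesics lie in $I^+(x)$, so $\partial J^+(x)\subset J^-(x')$.
If $\Sigma$ is a Cauchy hypersurface to the future of $x'$, then $J^+(x)\cap\Sigma$ is nonempty, compact and open in $\Sigma$.
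This is impossible.
\end{proof}

\subsection{Equivalences}
Let $P_j$ be wave operators on bundles $S_j$ over spacetimes $(M_j,g_j)$, $j=1,2$.

\begin{dfn}
An \emph{equivalence} on an open set $O\subset M_1$ consists of a local diffeomorphism $\Phi:O\to M_2$ preserving the time orientation and a bundle isomorphism $\Gamma:\Phi^*S_2\to S_1|_O$ such that
\[
P_1\Phi^\# = \lambda\,\Phi^\# P_2 ,
\qquad\text{where } \Phi^\# u:=\Gamma(u\circ\Phi),
\]
for a positive function $\lambda$.
We denote it briefly by $\Phi$.
\end{dfn}

Comparing principal symbols gives $\Phi^*g_2=\lambda g_1$.

Let $\Phi$ be injective on the open set $V\subset O$.
Sources $f_1\in C^\infty_c(V;S_1)$ and $f_2\in C^\infty_c(\Phi(V);S_2)$ \emph{correspond} if $f_1=\lambda\Phi^\#f_2$ on $V$.
We then call $u_1=E_1f_1$ and $u_2=E_2f_2$ \emph{corresponding solutions}.
They are defined on all of $M_1$ and $M_2$.

\begin{dfn}
The equivalence is \emph{compatible} if $u_1=\Phi^\#u_2$ on $O$ for all corresponding solutions.
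\end{dfn}

Thus compatibility says that the two propagators agree on $O\times O$.
If $M_1$ has noncompact Cauchy hypersurfaces, then every compatible equivalence is injective by Lemma~\ref{lem:separate}.
A bijective equivalence $M_1\to M_2$ is always compatible, because Green's operators are unique.
So operators can be recovered at best up to equivalence.

\subsection{Pseudoconvexity}

\begin{dfn}
A function $\psi$ is \emph{pseudoconvex} at $p$ if $g(d\psi,d\psi)\neq0$ at $p$ and $\mathrm{Hess}\,\psi(L,L)>0$ for all nonzero null vectors $L\in T_pM$ with $d\psi(L)=0$.
If, in addition, $d\psi(p)$ is spacelike, we call $\psi$ \emph{strictly null-convex} at $p$.
\end{dfn}

Both conditions are conformally invariant.
Functions with timelike gradient are pseudoconvex.
If $\psi$ is pseudoconvex at $p$, then every null geodesic through $p$ enters $\{\psi>\psi(p)\}$ immediately in at least one direction.

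We recall H\"ormander's Carleman estimate \cite[Thm.~28.2.3 and Prop.~28.3.3]{H85}.
Work in coordinates with $p=0$, let $\psi$ be pseudoconvex at $0$ with $\psi(0)=0$, and put $Q:=g^{\mu\nu}\partial_\mu\partial_\nu$.
For large $a$ and small $c_0>0$, the weight $\omega:=e^{a\psi}-1-c_0|x|^2$ satisfies
\begin{equation}
\int e^{2\tau\omega}\big(\tau|du|^2+\tau^3|u|^2\big)\,dx
\le
C\int e^{2\tau\omega}|Qu|^2\,dx
\label{eq:Carleman}
\end{equation}
for all large $\tau$ and all smooth $u$ supported in a fixed neighborhood of $0$.
Note that $\omega\le -c_0|x|^2$ on $\{\psi\le0\}$.

This implies \emph{unique continuation}.
If a smooth solution of $Pu=0$ on a neighborhood $U$ of $p$ vanishes on $U\cap\{\psi>0\}$, then it vanishes on a neighborhood of $p$ which is independent of $u$.

\section{The comparison theorem}

\subsection{Adapted coordinates}

\begin{lem}\label{lem:coord}
Let $\psi$ be pseudoconvex at $p\in M_1$ with $\psi(p)=0$.
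Let $\Phi$ be a compatible equivalence on an open set which contains $\{\psi>0\}$ near $p$.
Suppose that $\Phi$ has a limit $p_2\in M_2$ along some null geodesic in $\{\psi>0\}$ which tends to $p$.

Then neighborhoods of $p$ and $p_2$ can be identified with the same neighborhood $U$ of $0\in\R^{n+1}$, with $p=p_2=0$, and the bundles can be trivialized, so that the following holds.
\begin{enumerate}[(i)]
\item
On $U^+:=U\cap\{\psi>0\}$ both $\Phi$ and $\Gamma$ are the identity.
\item
We have $P_j=-g_j^{\mu\nu}\partial_\mu\partial_\nu+B_j^\mu\partial_\mu$ with matrix-valued functions $B_j^\mu$.
\item
For $\nu=0,\ldots,n$ there are solutions $X_j^\nu:U\to\R^r$ of $P_jX_j^\nu=0$ with first component $x^\nu$ and with $X_1^\nu=X_2^\nu$ on $U^+$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $p_1:=p$.
Since $\Phi$ is conformal, the image of the geodesic is a null pregeodesic ending at $p_2$.
Choose $y$ on the geodesic so close to $p$ that both final segments are short.
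Consider $r+n+1$ pairs of corresponding solutions with sources near $y$, and denote them by $e_{j,1},\ldots,e_{j,r}$ and $X_j^0,\ldots,X_j^n$.

We require that the $e_{j,i}$ form a frame near $p_j$, and that the first components $x_j^\nu$ of the $X_j^\nu$ in this frame have independent differentials at $p_j$.
For each $j$ this means that a polynomial in the $1$-jets is nonzero.
By Lemma~\ref{lem:jets} neither polynomial vanishes identically as a function of the sources.
Hence both requirements can be met simultaneously.

We use $x_j$ as coordinates and the $e_{j,i}$ as frames.
This gives (ii), because constant sections are now solutions.
At every point of $\{\psi>0\}$ near $p$ which $\Phi$ maps into the second chart, compatibility shows that $\Gamma$ matches the frames and that $x_2\circ\Phi=x_1$.
In particular, $x_1(p)=x_2(p_2)$.
We move this point to $0$ by subtracting multiples of $e_{j,1}$ from the $X_j^\nu$.

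Choose $U$ such that $U^+$ is connected.
The subset of $U^+$ where $\Phi=x_2^{-1}\circ x_1$ is closed, and we have just seen that it is open and nonempty.
This proves (i) and (iii).
\end{proof}

By continuity, $g_1$ and $g_2$ are conformal on $U\cap\{\psi\ge0\}$ and have the same time orientation there.
In particular, $\psi$ is pseudoconvex at $0$ for both.

\subsection{The estimate}
We remain in the situation of Lemma~\ref{lem:coord}.
For a real function $\phi$ we write $P_j\phi$ for the matrix $-(g_j^{\mu\nu}\partial_\mu\partial_\nu\phi)\,\id+B_j^\mu\partial_\mu\phi$.
If $d\phi$ is nonzero and null, then
\begin{equation}
P_j\big(v\,H(\phi-s)\big)
=
(P_jv)\,H(\phi-s)+\big((P_j\phi)v-2g_j(d\phi,dv)\big)\,\delta(\phi-s).
\label{eq:jump}
\end{equation}

\begin{dfn}\label{dfn:acc}
A nonzero null covector $\xi$ at $0$ is \emph{accessible} if there are smooth real functions $\phi_j(x)$ and smooth $r\times r$ matrix-valued functions $v_j(x,s)$, defined near $x=0$ and $s=0$, such that for $j=1,2$:
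\begin{enumerate}[(a)]
\item
$\phi_j(0)=0$, $d\phi_j(0)$ is a nonzero multiple of $\xi$, and $g_j(d\phi_j,d\phi_j)=0$;
\item
$P_jv_j(\cdot,s)=0$, and $v_j(0,0)$ is invertible;
\item
$\phi_1=\phi_2$ and $v_1=v_2$ where $\psi(x)>0$;
\item
$(P_j\phi_j)v_j=2g_j(d\phi_j,d_xv_j)$ where $s=\phi_j(x)$ and $\psi(x)\le0$.
\end{enumerate}
\end{dfn}

\begin{thm}[Comparison theorem]\label{thm:compare}
Suppose that the accessible covectors contain a nonempty open subset of the null cone.
Then $P_1$ is a positive function times $P_2$ near $0$.
In other words, the identity is an equivalence near $0$.
\end{thm}

\begin{proof}
a)
Fix a constant covector $\theta$ which is timelike at $0$.
The assumptions are unaffected if we multiply each $P_j$ by a positive function.
So we may assume $g_j(\theta,\theta)=-1$.
Then $P_1=P_2$ on $U^+$, and we have to show this near $0$.
Put
\[
k^{\mu\nu}:=g_1^{\mu\nu}-g_2^{\mu\nu},
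\qquad
D^\mu:=B_1^\mu-B_2^\mu,
\qquad
Q:=g_1^{\mu\nu}\partial_\mu\partial_\nu .
\]

Since $n\ge2$, a quadratic form which vanishes on an open subset of the null cone is a multiple of the metric.
Hence there are finitely many accessible covectors $\xi^\alpha$, spanning the cotangent space, such that every quadratic form is determined by its values on $\theta$ and the $\xi^\alpha$.
Let $\phi_j^\alpha$ and $v_j^\alpha$ be as in Definition~\ref{dfn:acc} and put
\[
h^\alpha:=\phi_1^\alpha-\phi_2^\alpha,
\qquad
w^\alpha:=v_1^\alpha-v_2^\alpha,
\qquad
Y^\nu:=X_1^\nu-X_2^\nu .
\]
Let $L^\alpha$ be the $g_1$-gradient of $\phi_1^\alpha$, acting on the variable $x$.
We define
\[
R(x):=\sum_\nu|dY^\nu|+\sum_\alpha\Big(|h^\alpha|+|dh^\alpha|+\big(|w^\alpha|+|L^\alpha w^\alpha|\big)\big|_{s=\phi_1^\alpha(x)}\Big).
\]
All these differences vanish on $U^+$.

b)
We show that $R$ controls the difference of the operators pointwise.
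The following estimates hold for $x$ and $s$ near $0$, and it suffices to check them on $\{\psi\le0\}$.
By (a),
\[
k(d\phi_1^\alpha,d\phi_1^\alpha)=-g_2(dh^\alpha,d\phi_1^\alpha+d\phi_2^\alpha)=\Oh(R).
\]
Together with $k(\theta,\theta)=0$ this gives $k=\Oh(R)$.

By (d), $P_j\phi_j^\alpha$ is the value of $2g_j(d\phi_j^\alpha,d_xv_j^\alpha)(v_j^\alpha)^{-1}$ at $s=\phi_j^\alpha$.
For $j=2$, evaluating at $s=\phi_1^\alpha$ instead costs $\Oh(|h^\alpha|)$.
Therefore $P_1\phi_1^\alpha-P_2\phi_2^\alpha=\Oh(R)$, that is,
\begin{equation}
D^\mu\partial_\mu\phi_1^\alpha=(Qh^\alpha)\,\id+\Oh(R).
\label{eq:trans}
\end{equation}
The $d\phi_1^\alpha$ span the cotangent space, so $D^\mu=b^\mu\,\id+\Oh(R)$ with real functions $b^\mu$.

The first component of the equation $P_jX_j^\nu=0$ says that the first component of $B_j^\mu\partial_\mu X_j^\nu$ vanishes.
Hence $D^\mu\partial_\mu X_1^\nu$ and $-B_2^\mu\partial_\mu Y^\nu$ have the same first component.
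This gives $b^\nu=\Oh(R)$, and so
\begin{equation}
|k|+|D|\le CR.
\label{eq:coeff}
\end{equation}
From \eqref{eq:trans}, $P_1Y^\nu=(P_2-P_1)X_2^\nu$ and $P_1w^\alpha=(P_2-P_1)v_2^\alpha$ we now get
\begin{equation}
|Qh^\alpha|+|QY^\nu|\le CR,
\qquad
|Qw^\alpha(x,s)|\le C\big(R(x)+|d_xw^\alpha(x,s)|\big).
\label{eq:system}
\end{equation}

c)
Let $\eps>0$ be small and let $\chi$ be a cutoff function supported in $\{|x|<\eps\}$ with $\chi\equiv1$ on $\{|x|\le\eps/2\}$.
Constants denoted by $C$ are independent of $\eps$, $\tau$ and $s$, while $C_\eps$ may depend on $\eps$.
Put
\[
N:=\int e^{2\tau\omega}\chi^2R^2\,dx,
\qquad
\kappa:=c_0\eps^2/4 .
\]
On $\supp(d\chi)\cap\{\psi\le0\}$ we have $\omega\le-\kappa$.
Let $u$ be one of the functions $\chi h^\alpha$, $\chi Y^\nu$ or $\chi w^\alpha(\cdot,s)$.
We insert \eqref{eq:system} into \eqref{eq:Carleman} and absorb the term with $d_xw^\alpha$.
For large $\tau$ this yields
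\begin{equation}
\int e^{2\tau\omega}\big(\tau|du|^2+\tau|u|^2+|Qu|^2\big)\,dx
\le
CN+C_\eps e^{-2\tau\kappa}.
\label{eq:bulk}
\end{equation}
Thus the terms of $R$ involving $h^\alpha$ and $Y^\nu$ contribute at most $C\tau^{-1}N+C_\eps e^{-2\tau\kappa}$ to $N$.

d)
It remains to estimate the traces of $w^\alpha$.
We drop the index $\alpha$.
Let $\Theta$ be a timelike vector field with the same time orientation as $L$.
For $u=\chi w(\cdot,s)$ consider the energy current
\[
J:=e^{2\tau\omega}\Big(\langle\Theta u,\nabla u\rangle-\tfrac12\big(g_1(du,du)+|u|^2\big)\Theta\Big),
\]
where we sum over the components of $u$.
Its divergence is bounded by a constant times the integrand in \eqref{eq:bulk}.
Moreover, $g_1(J,L)\ge c\,e^{2\tau\omega}(|Lu|^2+|u|^2)$ with $c>0$.
The divergence theorem on $\{\phi_1\ge s\}$ gives
\[
\int_{\{\phi_1=s\}}e^{2\tau\omega}\chi^2\big(|Lw|^2+|w|^2\big)\,dA
\le
CN+C_\eps e^{-2\tau\kappa},
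\]
where $dA$ is the Euclidean area element.
On $\supp\chi$ we have $|\phi_1|\le C\eps$.
We integrate over this range of $s$ and use the coarea formula.
It follows that the remaining terms of $R$ contribute at most $C\eps N+C_\eps e^{-2\tau\kappa}$ to $N$.

Altogether,
\[
N\le C(\eps+\tau^{-1})N+C_\eps e^{-2\tau\kappa}.
\]
We fix $\eps$ with $C\eps<1/2$ and let $\tau\to\infty$.
This shows that $\chi R=0$ on $\{\omega>-\kappa\}$.
So $R$ vanishes near $0$, and \eqref{eq:coeff} concludes the proof.
\end{proof}

\subsection{Continuation along a foliation}

\begin{lem}\label{lem:continue}
Let $M_1$ and $M_2$ have noncompact Cauchy hypersurfaces.
Let $\Phi$ be a compatible equivalence on an open set $O\subset M_1$ and put $A:=M_1\setminus O$.
Let $\psi\in C^\infty(M_1,\R)$ be pseudoconvex on $A\cap\{\psi>0\}$, and let $A\cap\{\psi\ge c\}$ be compact for all $c>0$.
Write $O_c:=O\cup\{\psi>c\}$.

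Suppose that for each $c>0$, each compatible extension of $\Phi$ to $O_c$ and each $p\in A\cap\{\psi=c\}$, the hypotheses of Lemma~\ref{lem:coord} and Theorem~\ref{thm:compare} hold for $\psi-c$.
Then $\Phi$ extends to a compatible equivalence on $O_0$.
\end{lem}

\begin{proof}
For large $c$ we have $O_c=O$.
By Zorn's lemma there is a compatible extension, again denoted by $\Phi$, to some $O_c$ with $c\ge0$, which has no compatible extension to any $O_{c'}$ with $0\le c'<c$.
Suppose $c>0$ and let $Z$ be the compact set $A\cap\{\psi=c\}$.

For $p\in Z$, Theorem~\ref{thm:compare} gives an equivalence $\Phi_p$ on a neighborhood $U_p$ of $p$ which agrees with $\Phi$ on $U_p\cap\{\psi>c\}$.
We shrink $U_p$ such that, by unique continuation,
\begin{equation}
u_1=\Phi_p^\#u_2 \quad\text{on } U_p
\label{eq:match}
\end{equation}
for all corresponding solutions with sources in $O_c$.
If $q\in Z\cap U_p$, then $\Phi_p(q)=\Phi_q(q)$ by continuity.
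Applying \eqref{eq:match} to the solutions which define adapted coordinates at $q$, we see that $\Phi_p$ and $\Phi_q$ have the same germ at $q$.
So these germs define an equivalence $\Phi'$ on a neighborhood $W$ of $Z$ which satisfies \eqref{eq:match}.

Let $x\in W\cap O_c$.
Then $\Gamma((E_2f)(\Phi x))=\Gamma'((E_2f)(\Phi'x))$ for all $f$ supported near $\Phi x$.
Lemmas~\ref{lem:separate} and~\ref{lem:jets} give $\Phi'x=\Phi x$ and $\Gamma'_x=\Gamma_x$.
Thus $\Phi$ extends to $O_c\cup W$.

Fix a compactly supported test section on $O_c\cup W$ and pair it with $E_1f_1-\Phi^\#E_2f_2$.
As a functional of $f_1$, the result is a smooth solution of the formally dual equation on $O_c\cup W$, by (E1).
It vanishes on $O_c$ by \eqref{eq:match}.
By unique continuation it vanishes on a neighborhood of $Z$ which is independent of the test section.
So the extension is compatible once $W$ is made smaller.
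By compactness, $O_c\cup W$ contains $O_{c'}$ for some $c'\in(0,c)$.
This is a contradiction.
\end{proof}

\section{The Calder\'on problem}

\subsection{The local problem}

\begin{thm}\label{thm:local}
Let $\psi$ be strictly null-convex at $p\in M_1$ with $\psi(p)=0$.
Let $\Phi$ be a compatible equivalence on an open set which contains $\{\psi>0\}$ near $p$.
Then there is an equivalence on a neighborhood of $p$ which agrees with $\Phi$ where $\psi>0$.
\end{thm}

\begin{proof}
We verify the hypotheses of Lemma~\ref{lem:coord} and Theorem~\ref{thm:compare}.

a)
Since $d\psi(p)$ is spacelike, there is a future-directed null geodesic which reaches $p$ from $\{\psi>0\}$.
There is also a future-directed timelike vector field near $p$ along which $\psi$ increases strictly.
Its flow for a short fixed time moves the final part of the geodesic, within $\{\psi>0\}$, into a compact subset $K$ of $\{\psi>0\}$.
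The image of this part under $\Phi$ is therefore a future-directed causal curve in $J^-(\Phi(K))$.
By global hyperbolicity it has an endpoint.
So Lemma~\ref{lem:coord} applies.

We shrink $U$ such that, for each $j$, it lies in a causally convex neighborhood in $M_j$ on which null segments are short and $\theta_\mu x^\mu$ is a time function.
Here $\theta$ is a suitable constant covector.

b)
Choose a $g_1$-null geodesic through $p$ which is tangent to $\{\psi=0\}$.
It enters $U^+$ in both directions.
Hence, for an open set of null covectors $\xi$, the future-directed $g_1$-null geodesic $\gamma$ in the direction of $\xi$ contains a segment in $U$ with consecutive points
\[
z,\ y_-,\ p,\ y_+ ,
\qquad\text{where } z,y_-,y_+\in U^+ .
\]
We show that all these $\xi$ are accessible.

Let $\mu$ be a timelike curve in $U^+$ with $\mu(0)=z$, and let $\phi_j$ be its retarded time for $g_j$.
By (E2) and compatibility, the two metrics have the same pairs of null-separated points in $U^+$.
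Therefore $\phi_1=\phi_2$ near $y_\pm$ and at the points of $U^+$ near $p$.
Passing to the limit, we find that $p$ lies on the future light cone of $z$ for $g_2$ as well.
So both $\phi_j$ are smooth near $p$, and they satisfy (a).

c)
Apply Lemma~\ref{lem:front} in $M_1$.
We get sources $f_s^\pm$ supported in small neighborhoods of $y_\pm$ in $U^+$, and a smooth $v_1$ with $v_1(0,0)$ invertible.
Let $u_{j,s}^\pm$ be the corresponding solutions $\mp E_1f_s^\pm$ and $\mp E_2(\lambda^{-1}f_s^\pm)$.
Near $p$ we have
\[
u_{1,s}^-=v_1H(\phi_1-s),
\qquad
u_{1,s}^+=v_1H(s-\phi_1).
\]
We define
\[
v_2(\cdot,s):=u_{2,s}^-+u_{2,s}^+ .
\]
Compatibility extends to distributional sources by continuity.
So $v_2=v_1$ on $U^+$ near $p$.

We claim that $v_2$ is smooth near $(0,0)$.
Let $U'$ be a small neighborhood of $p$.
By pseudoconvexity and compactness of the set of null directions, there is a neighborhood $U''$ of $p$ such that every $g_2$-null geodesic through $U''$ meets $U^+$ before leaving $U'$ in one of its two directions.
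Consider the Fr\'echet space of $H^{-m}\loc$-solutions of $P_2u=0$ on $U'$ which are smooth on $U'\cap U^+$.
By propagation of singularities \cite{DH72} its elements are smooth on $U''$.
By the closed graph theorem the restriction map to $C^\infty(U'')$ is continuous.
For every $\ell$, the map $s\mapsto v_2(\cdot,s)$ is a $C^\ell$-curve in this space if $m$ is large.
This proves the claim, and hence (b) and (c).

d)
It remains to check (d).
Near $p$, the solution $u_{2,s}^-$ equals $G_2^+(\lambda^{-1}f_s^-)$, and $u_{2,s}^+$ equals $G_2^-(\lambda^{-1}f_s^+)$.
Since $\phi_1=\phi_2$ near $y_\pm$, the source $f_s^-$ is supported in $J^+_{g_2}(\mu(s))$ and $f_s^+$ is supported outside $I^+_{g_2}(\mu(s))$.
By finite propagation speed,
\[
\supp (u_{2,s}^-)\subset\{\phi_2\ge s\},
\qquad
\supp (u_{2,s}^+)\subset\{\phi_2\le s\}
\]
near $p$.
The sources are square integrable in time with values in $H^{-1}$, because the front is transversal to spacelike hypersurfaces.
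By \cite[Thm.~13]{BTW15} with $k=0$, the solutions $u_{2,s}^\pm$ are therefore locally square integrable.
As their sum is $v_2$, we conclude that
\[
u_{2,s}^-=v_2H(\phi_2-s)
\]
near $p$.
Now (d) follows from \eqref{eq:jump} for both $j$.
\end{proof}

\subsection{The global problem}

\begin{thm}\label{thm:global}
Let $P_1$ and $P_2$ be wave operators over spacetimes with noncompact Cauchy hypersurfaces.
Let $\Phi$ be a compatible equivalence on an open set $O\subset M_1$ and put $A:=M_1\setminus O$.
Let $\psi\in C^\infty(M_1,\R)$ be strictly null-convex on $A\cap\{\psi>0\}$, and let $A\cap\{\psi\ge c\}$ be compact for all $c>0$.

Then $\Phi$ extends to an injective compatible equivalence on $O\cup\{\psi>0\}$.
\end{thm}

\begin{proof}
The proof of Theorem~\ref{thm:local} verifies the hypothesis of Lemma~\ref{lem:continue}.
Injectivity follows from Lemma~\ref{lem:separate}.
\end{proof}

Nothing is assumed about the geometry or the topology of $M_2\setminus\Phi(O)$ beyond the global assumptions on $M_2$.

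\begin{rem}\label{rem:gauge}
In the two classical cases the gauge freedom is smaller.

If $P_j=\Box_{g_j}$, and $\Gamma=\lambda=1$ on $O$, then the extension is an isometry.
Indeed, $\Gamma=\Phi^\#1$ solves $\Box_{g_1}\Gamma=0$, so $\Gamma=1$ by unique continuation along the levels of $\psi$.
The first-order part of $\Box_{g_1}=\lambda\Box_{\lambda g_1}$ then gives $(n-1)\,d\lambda=0$, and hence $\lambda=1$.

If $P_j=\Box_g+q_j$ with the same metric, and $\Phi$ and $\Gamma$ are the identity on $O$, then $q_1=q_2$ on $\{\psi>0\}$.
Indeed, in dimension at least three a conformal map of a connected open set is the identity if it is so near one point.
The first-order terms then give $d\Gamma=0$.
\end{rem}

\subsection{Boundary measurements}
Let $M=I\times\Sigma$, where $I$ is an open interval with coordinate $t$ and $\Sigma$ is connected and noncompact.
Let $\Omega\subset\Sigma$ be a compact domain with smooth boundary and put $A:=I\times\Omega$.
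Let $P_1$ and $P_2$ be wave operators on the same bundle which agree outside $A$.
We assume that $t$ is a Cauchy temporal function for both metrics and that $\partial A$ is timelike.
We also assume that both operators are formally selfadjoint with respect to a fixed nondegenerate fiber metric.
This covers $\Box_g+q$ and the operators given by a Hermitian connection and a Hermitian potential.

For a smooth section $b$ over $\partial A$ which vanishes at early times, there is a unique solution of $P_ju=0$ in $A$ with $u|_{\partial A}=b$ which vanishes at early times.
The \emph{Dirichlet-to-Neumann map} $\Lambda_j$ sends $b$ to the normal derivative of $u$ along $\partial A$.

\begin{cor}\label{cor:DN}
Suppose $\Lambda_1=\Lambda_2$, and let $\psi$ satisfy the assumptions of Theorem~\ref{thm:global} for $g_1$.
Then the identity of $M\setminus A$ extends to an injective compatible equivalence on $(M\setminus A)\cup\{\psi>0\}$.
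\end{cor}

\begin{proof}
Let $f$ be a smooth source with compact support outside $A$.
Inside $A$ we replace $G_1^+f$ by the solution of $P_2u=0$ with the same boundary values.
The normal derivatives match, so we obtain a solution of $P_2u=f$ on $M$ which vanishes at early times.
Hence $G_1^+f=G_2^+f$ outside $A$.
By selfadjointness the same holds for $G_j^-$.
So the identity is compatible, and Theorem~\ref{thm:global} applies.
\end{proof}

Agreement outside $A$ amounts to agreement of the Taylor series of the coefficients along $\partial A$.
For the determination of these from $\Lambda_j$ see \cite{SY18}.

\begin{cor}\label{cor:cylinder}
Let $I=\R$.
Let $g_0$ be a Riemannian metric on $\Omega$ which admits a strictly convex function without critical points.
Then there exists $\delta>0$ with the following property.
If $g_1|_A$ is conformal to a metric which is $\delta$-close to $-dt^2+g_0$ in the uniform $C^1$-norm, and if $\Lambda_1=\Lambda_2$, then $P_1$ and $P_2$ are equivalent by a diffeomorphism of $M$ which is the identity outside $A$.
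\end{cor}

\begin{proof}
Let $\rho>0$ be the convex function, extended smoothly to $\Sigma$, and put $\psi_m:=\rho-t^2/m$.
The set $A\cap\{\psi_m\ge0\}$ is compact.
On this set the first and second derivatives of $t^2/m$ are $\Oh(m^{-1/2})$.
For $-dt^2+g_0$, the gradient of $\rho$ is spacelike and $\mathrm{Hess}\,\rho$ is positive on all nonzero null vectors.
So $\psi_m$ is strictly null-convex on $A\cap\{\psi_m\ge0\}$ if $\delta$ is small and $m$ is large.
Applying Theorem~\ref{thm:global} successively for $m\to\infty$, we extend the identity to an injective equivalence $\Phi$ on $M$.

By injectivity, $\Phi(A)\subset A$.
Every point of $A$ can be joined to $\partial A$, in both time directions, by $g_1$-timelike curves of uniformly bounded $t$-duration.
Hence $t\circ\Phi-t$ is bounded.
Thus $\Phi$ is proper and therefore onto.
\end{proof}

Every Euclidean domain satisfies the assumption on $g_0$.
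Note that $g_2$ need not be close to anything and that the lower order terms may be arbitrarily large.

\section{The inverse Cauchy problem}

Let $P_1$ and $P_2$ be wave operators on the same bundle over $M$, with globally hyperbolic metrics $g_1$ and $g_2$.
We assume that the operators and the time orientations agree outside a compact set $A_0$.
Choose a Cauchy temporal function $t:M\to\R$ for $g_1$, with levels $\Sigma_c$, such that $A_0\subset\{0<t<1\}$.

An inextensible $g_2$-timelike curve eventually leaves $A_0$ in both directions.
It can cross $\Sigma_0$ and $\Sigma_1$ only in the direction of increasing $t$.
So $\Sigma_0$ and $\Sigma_1$ are Cauchy hypersurfaces for $g_2$ too.
By \cite[Cor.~14]{BTW15}, solving $P_ju=0$ defines isomorphisms
\[
\mathcal{U}_j: H^k_c(\Sigma_0)\oplus H^{k-1}_c(\Sigma_0)\to H^k_c(\Sigma_1)\oplus H^{k-1}_c(\Sigma_1)
\]
for all $k$.
We call $\mathcal{U}_j$ the \emph{Cauchy evolution} of $P_j$.

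\begin{thm}\label{thm:Cauchy}
Let the Cauchy hypersurfaces be noncompact.
Then $\mathcal{U}_1=\mathcal{U}_2$ if and only if $P_1$ and $P_2$ are equivalent by a diffeomorphism of $M$ and a bundle isomorphism which are the identity outside a compact subset of $\{0<t\le1\}$.

If $P_j=\Box_{g_j}$, the diffeomorphism is an isometry.
\end{thm}

\begin{proof}
Such an equivalence maps solutions to solutions and preserves the Cauchy data on $\Sigma_0$ and $\Sigma_1$.
Conversely, suppose $\mathcal{U}_1=\mathcal{U}_2$.

a)
Let $A$ be the compact set $J_{g_1}^+(A_0)\cap\{t\le1\}$ and put $O:=M\setminus A$.
We check that the identity on $O$ is compatible.
Two spatially compact solutions of $P_ju_j=0$ agree at early times if and only if they agree at late times.
In that case they agree on $O$, by finite propagation speed.
If $f$ is supported in $\{t>1\}$, then $G_1^+f=G_2^+f$, so the $E_jf$ agree at late times.
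If $f$ is supported outside $J_{g_1}^+(A_0)$, then $G_1^-f=G_2^-f$, so they agree at early times.
A partition of unity gives $E_1f=E_2f$ on $O$ for all $f$ supported in $O$.

We will apply Lemma~\ref{lem:continue} with $\psi=t$.
So let $\Phi$ be a compatible extension to $O_c$ and let $p\in A\cap\Sigma_c$.
Fix $\eta>0$ with $A\subset\{t>\eta\}$.
Since $\Phi$ is injective and is the identity on $\{t\le\eta\}$, it maps $\{t>c\}$ into $\{t>\eta\}$.
A past-directed null geodesic tending to $p$ is therefore mapped to a past-directed causal curve to the future of $\Sigma_0$.
This curve has an endpoint $p_2$, with $t(p_2)\ge\eta$.
So Lemma~\ref{lem:coord} applies.
We write $p_1:=p$.
By continuity, in the adapted frames,
\begin{equation}
E_1(p_1,\cdot)=E_2(p_2,\cdot)
\quad\text{on }\{t<\eta\}.
\label{eq:kernels}
\end{equation}
By (E2), a null geodesic in $\{t<\eta\}$ continues to $p_1$ for $g_1$ if and only if it continues to $p_2$ for $g_2$.

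b)
We look for such a geodesic which is achronal for both metrics.
The set
\[
K:=\Sigma_0\cap\big(J_{g_1}^-(p_1)\cup J_{g_2}^-(p_2)\big)
\]
is compact and nonempty.
Since $\Sigma_0$ is connected and noncompact, $K$ has a boundary point $z_0$.
This point lies in neither of the open sets $I_{g_j}^-(p_j)$, but in one of the sets $J_{g_j}^-(p_j)$.
So for one $j$ a null geodesic runs from $z_0$ to $p_j$.
By a), the geodesic with the same initial direction for the other metric reaches the other point.
Both segments are achronal, because $z_0\notin I_{g_j}^-(p_j)$.

If we remove a short initial piece, both segments become regular.
Regularity is open, so we can vary the direction at $p_1$ and use a) again.
For an open set of null covectors $\xi$ we obtain regular $g_j$-null segments $\gamma_j$ from a common point $z\in\{t<\eta\}$ to $p_j$.
They coincide near $z$, and $\gamma_1$ arrives in the direction of $\xi$.
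They remain regular when prolonged slightly.
We show that these $\xi$ are accessible.

c)
Let $\mu$ be a timelike curve with $\mu(0)=z$ and let $\phi_j$ be its retarded times.
They coincide near $z$.
We apply Lemma~\ref{lem:front} to both operators, with the same point $y_-$ close to $z$ and the same sources $f_s^-$.
In adapted coordinates this gives
\[
E_jf_s^-=W_jH(\phi_j-s)
\]
near $0$, with smooth $W_j(x,s)$ and invertible $W_j(0,0)$.
For $t>c$ the left hand sides agree.
Comparing the jumps, we find that $\phi_1=\phi_2$ for $t\ge c$, and that $W_1=W_2$ on $\{t\ge c,\ \phi_1\ge s\}$.

Let $v_j(\cdot,s)$ be the local solution of $P_jv_j=0$ which has the same $1$-jet as $W_1(\cdot,s)$ along $\Sigma_c$.
It is smooth in $(x,s)$.
Since $P_1=\lambda P_2$ for $t>c$, we have $v_1=v_2$ there.
This gives (a), (b) and (c).

Let $x$ be near $0$ with $t(x)\le c$ and $\phi_j(x)>s$.
Then $J_{g_j}^+(x)\cap\{t\le c\}$ is contained in $\{\phi_j>s\}$.
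On this set $v_j$ and $W_j$ solve the same equation with the same Cauchy data on $\Sigma_c$.
Hence $v_j=W_j$ on $\{t\le c,\ \phi_j\ge s\}$, and (d) follows from \eqref{eq:jump}.

d)
By Lemma~\ref{lem:continue}, the identity of $O$ extends to a compatible equivalence on $M$.
It is injective.
It is the identity outside a compact set, hence proper and onto.
The last assertion follows as in Remark~\ref{rem:gauge}.
\end{proof}

The theorem fails for compact Cauchy hypersurfaces.

\begin{ex}
Let $M=\R\times S^3$ and $P_j=\Box_{g_j}+1$ with $g_j=-N_j(t)^2dt^2+g_{S^3}$.
Choose $N_1=1$, and $N_2\ge1$ such that $N_2-1$ has compact support in $(0,1)$ and integral $2\pi$.
The eigenvalues of $\Delta_{S^3}+1$ are squares of integers, so all solutions are $2\pi$-periodic in proper time.
Therefore $\mathcal{U}_1=\mathcal{U}_2$.
But null geodesics from $\Sigma_0$ to $\Sigma_1$ contain conjugate points for $g_2$ and none for $g_1$.
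So no conformal diffeomorphism maps one slab onto the other.
\end{ex}

\section*{Appendix. Waves with a sharp front}

The following lemma is a localized form of the classical progressive wave expansion, see \cite[Ch.~3]{F75}.
We trivialize the bundle along the geodesic and write $r$-tuples of sections as matrices.

\begin{lem}\label{lem:front}
Let $\gamma$ be a regular future-directed null segment with consecutive distinct points $z,y_-,p,y_+$, starting at $z$.
Let $\phi$ be the retarded time of a timelike curve $\mu$ with $\mu(0)=z$.
Let $V_\pm$ be small neighborhoods of $y_\pm$.
Then, for $s$ near $0$, there are sources $f_s^\pm$ with the following properties.
\begin{enumerate}[(i)]
\item
They have the form $b\,H(\phi-s)+b'\delta(\phi-s)+b''$, where the coefficients are smooth in $(x,s)$ and have compact support in $V_\pm$.
\item
We have $\supp(f_s^-)\subset\{\phi\ge s\}$ and $\supp(f_s^+)\subset\{\phi\le s\}$.
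\item
There is a smooth $v(x,s)$ with $v(p,0)$ invertible such that, near $p$,
\[
Ef_s^-=vH(\phi-s),
\qquad
-Ef_s^+=vH(s-\phi).
\]
\end{enumerate}
Apart from the choice of a sufficiently thin tube around $\gamma$, the construction of $f_s^-$ only involves $P$ and $\phi$ in $V_-$.
\end{lem}

\begin{proof}
The function $\phi$ is smooth near the part of $\gamma$ from $y_-$ to $y_+$.
The coefficient of $\delta(\phi-s)$ in $P(aH(\phi-s))$ is $-Ta$, where $T$ is a first-order operator which differentiates only along $\nabla\phi$.
We solve the transport equations
\[
Ta_0=0,
\qquad
Ta_{m+1}=Pa_m
\]
with initial values on a transversal hypersurface through $y_-$.
For $a_0$ we take a bump function at $y_-$ times the identity matrix, and for the other $a_m$ we take zero.
Then all $a_m$ are supported in a thin tube of integral curves of $\nabla\phi$, and $a_0$ is invertible along $\gamma$.

By Borel's lemma there is a smooth $a(x,s)$, supported in the tube, with Taylor series $\sum_m a_m(\phi-s)^m/m!$ along $\{s=\phi\}$.
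Put
\[
a^-:=aH(\phi-s),
\qquad
a^+:=aH(s-\phi).
\]
By construction $Pa^-$ is smooth in $(x,s)$, and hence so is $Pa^+=Pa-Pa^-$.

Let $\chi$ be a cutoff function along the tube which rises from $0$ to $1$ within $V_-$ and falls back to $0$ within $V_+$.
Let $\chi_\pm\in C_c^\infty(V_\pm)$ equal $1$ near the part of $\supp(d\chi)$ in the tube which lies in $V_\pm$.
We define
\[
f_s^\pm:=\chi_\pm P(\chi a^\pm).
\]
Then (i) and (ii) hold.

We have $\chi a^-=G^+P(\chi a^-)$.
The term $\chi_+P(\chi a^-)$ does not contribute to this near $p$, by causality.
The remainder $(1-\chi_--\chi_+)P(\chi a^-)$ is smooth and supported in $J^+(\mu(s))$.
Hence, near $p$,
\[
Ef_s^-=G^+f_s^-=a^--e^-,
\]
where $e^-$ is smooth in $(x,s)$ and supported in $\{\phi\ge s\}$.
In the same way $-Ef_s^+=G^-f_s^+=a^+-e^+$ near $p$, where $e^+$ is smooth and supported in $\{\phi\le s\}$.
Both $e^\pm$ vanish on $\{s=\phi\}$.
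Thus $v:=a-e^--e^+$ satisfies (iii).
\end{proof}

\end{document}
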